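\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\avr}[1]{\langle#1\rangle}
\newcommand{\cD}{{\cal D}}
\newcommand{\cA}{{\cal A}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\sect}[1]{\stepcounter{section}\subsection*{\thesection. #1}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Integrable natural systems on flat tori are separable
\footnotetext{AMS subject classification 37J30, 70H06, 70H07, 70H20}}
\author{Claude}
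\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a natural Hamiltonian system on a flat two-torus, with a real-analytic potential, has a real-analytic first integral independent of the energy only if the potential separates in orthogonal directions. It suffices that the integral be defined near one energy level above the maximum of the potential. For a $C^\infty$ potential on a flat torus of any dimension, separability follows from the existence of a complete set of integrals polynomial in the momenta, of arbitrary degrees. This proves Kozlov's conjecture for these systems. The proof studies the Hamilton--Jacobi equation near a resonance, at the complex singularities of the resonant pendulum.
\end{abstract}

\sect{Introduction and main result}

The purpose of this paper is to determine the potentials for which the motion of a particle on a flat torus is integrable. The answer has been known when the potential is a trigonometric polynomial, or when the additional integral has low degree in the momenta. We remove both restrictions.

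Let $\Lambda$ be a lattice in the Euclidean space $\R^d$, let $\T^d=\R^d/\Lambda$, and let $\Lambda^*=\{k:\,k\cdot\Lambda\subset2\pi\Z\}$. On $T^*\T^d$ consider
\begin{equation}\label{ham}
H(x,y)=\tfrac12|y|^2+V(x),\qquad V(x)=\sum_{k\in\Lambda^*}\hat V(k)e^{ik\cdot x},
\end{equation}
where $V$ is real. Since $\Lambda$ is arbitrary, this covers every positive definite kinetic energy with constant coefficients. The {\em spectrum} of $V$ is the set of $k\ne0$ with $\hat V(k)\ne0$. We call $V$ {\em separable} if any two vectors of its spectrum are parallel or orthogonal. In this case $V=\sum V_j(e_j\cdot x)$ for an orthonormal basis $e_1,\ldots,e_d$, and the functions $\frac12(e_j\cdot y)^2+V_j$ are $d$ independent integrals.

A well-known conjecture, associated with Kozlov (see \cite{Ko}, \cite{DK}), says that there are no other integrable cases. In its usual form it states that if $d=2$ and (\ref{ham}) has a polynomial integral independent of $H$, then it has one of degree at most two. Kozlov and Treschev \cite{KT} proved that complete polynomial integrability implies separability when $V$ is a trigonometric polynomial, in any dimension. For general potentials on $\T^2$ the conjecture has been proved one degree at a time: degree three by Bialy \cite{Bi} and Denisova and Kozlov \cite{DK}, degree four by Denisova, Kozlov and Treschev \cite{DKT}, and degree five, for analytic $V$, by Mironov \cite{Mi}. The papers \cite{DK}, \cite{DKT} also contain results for higher degrees under restrictions on the spectrum. These are the strongest results on the conjecture known to us. For related rigidity results on deformations of Liouville metrics see \cite{He}.

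We work with the Hamilton--Jacobi equation, as in the approach of Rudnev and Ten \cite{RT} to separatrix splitting, which builds on \cite{Sa}, \cite{LMS}. There, near a resonance, invariant Lagrangian manifolds are described by generating functions. The difference of two such functions satisfies a transport equation along the flow of a pendulum and a rotator, and the complex singularities of the pendulum control its Fourier coefficients. In \cite{RT} this gives an upper bound for the splitting.

We use a similar equation as an obstruction. At high energy each line in the spectrum of $V$ is a resonance, with its own pendulum. We compare the generating function of the invariant tori with that of a separable system. If all but finitely many resonant tori survive, the transport equation for the difference must have a single-valued solution near each singularity of the pendulum. This forces the remaining part of the potential to be symmetric about the singularity. For a real potential the singularities come in conjugate pairs, and two such symmetries are incompatible unless $V$ is separable. Entire potentials are treated by a similar argument at infinity.

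For $d=2$ and $E>\max V$, call a primitive class $\ell\in\Lambda$ {\em filled} at energy $E$ if every point of $\T^2$ lies on a shortest closed curve of class $\ell$ for the Jacobi metric $(E-V)|dx|^2$. Our main results are as follows.

\begin{theorem}\label{one}
Let $d=2$ and let $V$ be real-analytic. The following are equivalent.
\begin{enumerate}
\item For some $E_0>\max V$, there is a real-analytic first integral $F$ on a connected neighbourhood of $\{H=E_0\}$, with $dF\wedge dH\not\equiv0$.
\item For uncountably many energies $E>\max V$, all but finitely many primitive classes are filled.
\item $V$ is separable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{two}
Let $d\ge2$ and $V\in C^\infty(\T^d)$. The system (\ref{ham}) has $d$ first integrals, polynomial in $y$ with coefficients in $C^\infty(\T^d)$ and independent at some point, if and only if $V$ is separable.
\end{theorem}

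The integrals in Theorem \ref{two} are not assumed to commute. The conjecture in its usual form is an immediate consequence.

\begin{corollary}
If a system (\ref{ham}) on $\T^2$ with a $C^\infty$ potential has a polynomial integral independent of $H$, of any degree, then it has one of degree at most two.
\end{corollary}

\noindent{\em Remark.} The spectrum of the toroidal pendulum of \cite{RT} with two degrees of freedom occupies three lines. By Theorem \ref{one} it has no additional analytic integral, whatever the arm lengths. This was expected in \cite{RT}, where the question is not pursued.

\medskip\noindent{\em Remark.} It is essential that $V$ is real. The periodic Toda lattice and the elliptic Calogero--Moser system give complex, non-separable, integrable potentials which are holomorphic near the real torus. Flatness is also used throughout: we prove nothing about the corresponding conjecture for arbitrary geodesic flows on $\T^2$. Nor do we treat non-polynomial integrals when $d\ge3$.

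\medskip\noindent{\em Remark.} Besides \cite{RT}, we draw on the following ideas. Secular sets go back to Poincar\'e, and their use at all orders is that of \cite{KT}. Lemma \ref{dich} adapts the dichotomy for periodic tori of Arnaud, Massetti and Sorrentino \cite{AMS}. The link between trivial monodromy and symmetry about a pole is familiar for Schr\"odinger operators, see \cite{DG}, \cite{Ta}. The rescaling of entire functions is a form of the Wiman--Valiron method \cite{Ha}.

\medskip
From now on we assume $\hat V(0)=0$, which only shifts the energy.

\sect{Resonant tori analysis}

In this section $d=2$ and $V$ is real-analytic. Let $I\ni0$ be the open interval of those $\eps$ for which $1-2\eps V>0$ on $\T^2$. Let $d_\eps$ be the distance on $\R^2$ for the metric $(1-2\eps V)|dx|^2$. The geodesics of this metric are the trajectories of
\[
H_\eps=\tfrac12|y|^2+\eps V(x)
\]
on the level $H_\eps=\frac12$. For $\eps=1/(2E)$ they are also the trajectories of $H$ with energy $E$. For a primitive class $\ell$ put
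\[
X_\ell=\{\eps\in I:\ d_\eps(x,x+\ell)\mbox{ does not depend on }x\}.
\]
Thus $\ell$ is filled at energy $E$ exactly when $1/(2E)\in X_\ell$.

We use the following classical facts about a Riemannian two-torus \cite{Hed}, \cite{Ba}. The shortest closed curves of a primitive class are simple closed geodesics. Any two of them are disjoint or coincide. Their lifts to $\R^2$ minimize length between any two of their points.

\begin{lemma}\label{fill}
In Theorem \ref{one}, (i) implies (ii).
\end{lemma}
\pf For $E$ near $E_0$ the level $\{H=E\}$ is a compact connected analytic three-manifold in the domain of $F$. Since $dF\wedge dH\not\equiv0$, the function $F$ is constant on at most countably many of these levels. Fix any other level. On it $F$ has finitely many critical values.

Let $Z$ be a critical level set of $F$. It is a compact analytic set of dimension at most two, hence a finite simplicial complex \cite{Lo}. Let $Z'$ consist of the points near which $Z$ is a topological surface. Both $Z'$ and $Z\setminus Z'$ are invariant under the flow. The set $Z\setminus Z'$ is a finite graph, so it contains finitely many periodic orbits. The surface $Z'$ has finite topological type, so pairwise disjoint simple closed curves in it represent finitely many free homotopy classes. Hence the periodic orbits on all the critical level sets represent finitely many elements of $\Lambda$.

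Let $\ell$ be any other primitive class. A shortest closed geodesic of class $\ell$ then lifts to an orbit on a Liouville torus. All orbits on this torus are closed and homotopic. As the torus is Lagrangian, they have the same action $\oint y\,dx$, that is, the same Jacobi length. So they all project to shortest geodesics of class $\ell$. The projection of the Liouville torus to $\T^2$ is therefore injective, and by invariance of domain it is onto. $\Box$

\begin{lemma}\label{dich}
If $X_\ell$ has an accumulation point in $I$, then $X_\ell=I$.
\end{lemma}
\pf The set $X_\ell$ is closed in $I$. Let $\eps_0\in X_\ell$. A minimizing segment from $x$ to $x+\ell$ projects to a shortest closed curve of class $\ell$, so it remains minimizing beyond $x+\ell$. It is thus the only minimizer, and its ends are not conjugate. By compactness and the implicit function theorem, $d_\eps(x,x+\ell)$ is analytic in $(x,\eps)$ near $\T^2\times\{\eps_0\}$. So near $\eps_0$ the set $X_\ell$ is the zero set of the analytic function $\int|\nabla_xd_\eps(x,x+\ell)|^2dx$. It follows that the accumulation points of $X_\ell$ form an open and closed subset of $I$. $\Box$

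\medskip
There are only countably many finite sets of classes. So under (ii) one finite set of exceptions serves for uncountably many energies, and Lemma \ref{dich} gives the conclusion of this section.

\begin{proposition}\label{allE}
If (ii) of Theorem \ref{one} holds, then $X_\ell=I$ for all but finitely many primitive classes $\ell$.
\end{proposition}

\sect{Hamilton--Jacobi theory}

In this section $V\in C^\infty(\T^d)$.

\subsubsection*{Notation}
We look for a formal solution $S=\sum_{n\ge1}\eps^nS_n(x,p)$, with zero mean in $x$, of
\begin{equation}\label{hj}
\tfrac12|p+\nabla S|^2+\eps V=\tfrac12|p|^2+\sum_{n\ge2}\eps^nc_n(p).
\end{equation}
Here $\nabla=\nabla_x$. At order $n$ this reads $p\cdot\nabla S_n+R_n=c_n$, where $c_1=0$ and
\[
R_1=V,\qquad R_n=\tfrac12\sum_{a+b=n}\nabla S_a\cdot\nabla S_b\quad(n\ge2).
\]
Thus $c_n$ is the mean of $R_n$, and
\begin{equation}\label{four}
\hat S_n(k,p)=\frac{i\hat R_n(k,p)}{k\cdot p},\qquad k\ne0.
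\end{equation}

\begin{definition}
Let $\Delta(p)$ be a finite product of linear forms $k\cdot p$, $k\in\Lambda^*\setminus\{0\}$. The potential is {\em $\Delta$-regular to order $n$} if $S_1,\ldots,S_n$ exist and each $\Delta^{2a-1}S_a$, $a\le n$, is a polynomial in $p$ with coefficients in $C^\infty(\T^d)$. It has a {\em finite secular set} if, for one and the same $\Delta$, it is $\Delta$-regular to every order.
\end{definition}

The function $S_n$ is homogeneous of degree $1-2n$ in $p$. Taking $n=1$ in (\ref{four}) shows that if $V$ has a finite secular set, then its spectrum lies on finitely many lines.

\begin{lemma}\label{step}
Let $V$ be $\Delta$-regular to order $n-1$. Suppose that whenever $k\cdot p$ does not divide $\Delta$, the rational function $\hat R_n(k,p)$ vanishes on the hyperplane $k\cdot p=0$. Then $V$ is $\Delta$-regular to order $n$.
\end{lemma}
\pf The function $\Delta^{2n-2}R_n$ is a polynomial in $p$ with smooth coefficients. For every $k\neq0$ the polynomial $\Delta^{2n-1}\hat R_n(k,\cdot)$ is divisible by $k\cdot p$. For polynomials $Q$ of bounded degree one has $\|Q\|\le C|k|^{-1}\|(k\cdot p)Q\|$, by compactness of the unit sphere. So the quotients decay rapidly in $k$. $\Box$

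\medskip
Suppose $V$ is $\Delta$-regular to order $n-1$ and $\Delta(p_0)\ne0$. The generating function $p\cdot x+\sum_{a<n}\eps^aS_a(x,p)$ defines a canonical change of variables $(x,y)\mapsto(\vartheta,p)$ near $\T^d\times\{p_0\}$, which is $O(\eps)$-close to the identity. In the new variables
\begin{equation}\label{nf}
H_\eps=\tfrac12|p|^2+\sum_{a<n}\eps^ac_a(p)+\eps^nR_n(\vartheta,p)+O(\eps^{n+1}).
\end{equation}

\subsubsection*{Rigidity theorem}
Both main theorems rest on the following statement, whose proof occupies section 5.

\begin{theorem}\label{three}
If $V\in C^\infty(\T^2)$ is real and has a finite secular set, then $V$ is separable.
\end{theorem}

\sect{Conclusion of the proof of Theorems \ref{one} and \ref{two}}

In both theorems, a separable potential has the quadratic integrals written down in section 1.

\subsubsection*{Analytic integrals}
By Lemma \ref{fill} and Theorem \ref{three}, it remains to show that (ii) implies a finite secular set. For each of the finitely many exceptional classes in Proposition \ref{allE}, choose a nonzero $k\in\Lambda^*$ orthogonal to it. Let $\Delta$ be the product of the corresponding forms $k\cdot p$.

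Suppose $V$ is $\Delta$-regular to order $n-1$, and $k\cdot p$ does not divide $\Delta$. Let $\ell$ be a primitive class orthogonal to $k$ and put $p_0=\ell/|\ell|$. Then $\Delta(p_0)\ne0$ and $X_\ell=I$. For each $x$ and each small $\eps>0$, a shortest closed geodesic of class $\ell$ passes through $x$. As $\eps\to0$, the corresponding periodic orbit of $H_\eps$ tends to $(x+\tau p_0,p_0)$, $0\le\tau\le|\ell|$.

By (\ref{nf}), along this orbit $\dot p=-\eps^n\nabla R_n+O(\eps^{n+1})$. The total change of $p$ over a period is zero, so
\[
\int_0^{|\ell|}\nabla R_n(x+\tau p_0,p_0)\,d\tau=0\quad\mbox{for all }x.
\]
Hence $\hat R_n(k,p_0)=0$. By homogeneity, Lemma \ref{step} applies, and induction on $n$ proves Theorem \ref{one}. $\Box$

\subsubsection*{Polynomial integrals}
By Proposition \ref{lead} there are $d$ polynomial integrals whose leading homogeneous parts $f_1(y),\ldots,f_d(y)$ do not depend on $x$ and have a Jacobian $J\not\equiv0$. By reversibility we may take each of these integrals to be even or odd in $y$. Rescaling $y$ then gives integrals $f_i(y)+O(\eps)$ of $H_\eps$ which are polynomial in $\eps$. Let $\Delta$ be the product of the pairwise non-proportional forms $k\cdot p$ that divide $J$.

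Suppose $V$ is $\Delta$-regular to order $n-1$. In the variables (\ref{nf}), write one of the integrals as $f_i(p)+\sum\eps^aF_a(\vartheta,p)$. For $a<n$ we get successively $p\cdot\nabla F_a=0$, so these $F_a$ do not depend on $\vartheta$. At order $n$ we get
\[
(k\cdot p)\hat F_n(k,p)=(k\cdot\p_pf_i)\hat R_n(k,p).
\]
If $k\cdot p$ does not divide $\Delta$, then $J\Delta\ne0$ at a generic point of the hyperplane $k\cdot p=0$. At such a point $k\cdot\p_pf_i\ne0$ for some $i$, and so $\hat R_n(k,p)=0$. By Lemma \ref{step} and induction, $V$ has a finite secular set. For $d=2$ this completes the proof.

Let $d\ge3$ and let $\Pi$ be a plane spanned by two vectors of the spectrum. The sum $V^\Pi$ of the Fourier modes of $V$ in $\Pi$ is a function on a flat two-torus. By Theorem \ref{three}, it suffices to show that $V^\Pi$ has a finite secular set.

Choose $q\perp\Pi$ with $k\cdot q\ne0$ for all $k\in\Lambda^*\setminus\Pi$. Put $p=p'+Lq$, where $p'\in\Pi$ is generic and $L\to\infty$. Then $\Delta(p)=\Delta^\Pi(p')(cL^b+O(L^{b-1}))$ for some $b$ and $c\neq0$, where $\Delta^\Pi$ is the product of the factors of $\Delta$ with $k\in\Pi$.

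Assume that for $a<n$ the functions $S_a$ converge in $C^\infty$ to the coefficients $S_a^\Pi$ of the series for $V^\Pi$. By (\ref{four}), $\hat S_n(k,p)$ tends to zero if $k\notin\Pi$, and to $\hat S^\Pi_n(k,p')$ if $k\in\Pi$. Therefore the polynomial $\Delta^{2n-1}S_n$ has degree at most $b(2n-1)$ in $L$, and its coefficient of that degree is $(c\Delta^\Pi)^{2n-1}S_n^\Pi$. So the convergence holds in $C^\infty$ at order $n$ too, and $(\Delta^\Pi)^{2n-1}S^\Pi_n$ is a polynomial in $p'$ with smooth coefficients. This proves Theorem \ref{two}. $\Box$

\sect{Proof of Theorem \ref{three}}

Suppose that $V$ has a finite secular set and is not separable. Then
\[
V=\sum_{j=1}^NV_j(e_j\cdot x),
\]
where the unit vectors $e_j$ span distinct lines, and the $V_j$ are real, periodic, non-constant and have zero mean. Since we are in the plane, for every $j$ there is an $i\ne j$ with $e_i\cdot e_j\ne0$.

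\subsubsection*{Equations near a resonance}
Single out any one of the lines and give it the label $1$. Choose Cartesian coordinates with $e_1=(1,0)$ and $e_j=(\cos\varphi_j,\sin\varphi_j)$. Put
\[
U(x_1)=V_1(x_1),\qquad G=V-U,\qquad \theta=\max_{j\ne1}|\cos\varphi_j|\in(0,1).
\]
Functions on $\T^2$ are periodic in $x_2$, because $e_1$ is parallel to a vector of $\Lambda^*$. Let $\avr f$ be the mean of $f$ in $x_2$, let $\{f\}=f-\avr f$, and let $f^t(x_1)$ be the coefficient of $e^{itx_2}$ in $f$. We have $\avr G=0$, and for $t\ne0$
\begin{equation}\label{Gt}
G^t(x_1)=\sum_{j\ne1}a_{j,t}\,e^{itx_1\cot\varphi_j},
\end{equation}
with distinct numbers $\cot\varphi_j$. For some $t$, the function $G^t$ is not constant.

Let $\delta(s)=\Delta(1,s)$. Call a function of $(x,s)$ {\em admissible} if its product with some power of $\delta$ is a polynomial in $s$ with smooth coefficients. Substitute $p=(1+\sum_{n\ge2}\eps^nb_n(s),\,s)$ into (\ref{hj}), choosing the $b_n$ recursively so that the right-hand side becomes $\frac12(1+s^2)$. The $b_n$ are admissible. After this substitution put $\Sigma=\{S\}$ and $\psi=p_1+\p_1\avr S$. The mean and the oscillating part of (\ref{hj}) become
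\begin{align}
&\psi^2=1-2\eps U-\avr{|\nabla\Sigma|^2},\label{mean}\\
&\psi\,\p_1\Sigma+s\,\p_2\Sigma+\eps G+\tfrac12\{|\nabla\Sigma|^2\}=0.\label{osc}
\end{align}
The series $\psi=1+\sum\eps^n\psi_n$ and $\Sigma=\sum\eps^n\Sigma_n$ have admissible coefficients. Here $\psi$ is the momentum of the pendulum and $s$ is the frequency of the rotator.

\begin{lemma}\label{local}
After multiplication by a power of $\delta$, the coefficients of $\psi_n$ and $\Sigma_n$ in $s$ are given by finite expressions, homogeneous of degree $n$ in $(U,G)$. These are built from sums, products, derivatives, means in $x_2$ and zero-mean primitives in $x_2$. Every term of $\Sigma$ contains $G$, and every term of $\psi-\sqrt{1-2\eps U}$ contains $G$ at least twice.
\end{lemma}
\pf Use induction on $n$. Equation (\ref{mean}) gives $\psi_n$. After clearing denominators, (\ref{osc}) takes the form
\[
(\p_1+s\p_2)\sum_as^af_a=\sum_as^aQ_a,
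\]
where both sums are finite, the $f_a$ have zero mean in $x_2$, and the $Q_a$ are already known. So $f_{a-1}=\p_2^{-1}(Q_a-\p_1f_a)$, which determines the $f_a$ from the top degree down. $\Box$

\medskip
On the harmonic $t$, the operator $s\p_2$ is multiplication by $\lambda=its$. We eliminate $\lambda$ by the following rule. If $\cA$ is a linear operator independent of $\lambda$ and $f$ is a polynomial in $\lambda$, then
\begin{equation}\label{elim}
(\cA+\lambda)f=\sum_a\lambda^aQ_a\quad\Longrightarrow\quad\sum_a(-\cA)^aQ_a=0,
\end{equation}
because the second sum telescopes.

\begin{lemma}\label{second}
Let $W$ be a periodic primitive of $U$ and let $t\ne0$. There are polynomials $q\ne0$ and $q_{ij}$, with $\deg q_{ij}\le\deg q$, such that
\begin{equation}\label{sec}
q(-\p_1)\big(W\,\p_1G^t\big)=\sum_{i,j\ne1}q_{ij}(\p_1)(V_iV_j)^t.
\end{equation}
Here $V_j$ stands for $V_j(e_j\cdot x)$.
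\end{lemma}
\pf At first order, $\psi_1=-U$ and $\nabla\Sigma_1=-\sum_{j\ne1}e_jV_j/(\cos\varphi_j+s\sin\varphi_j)$. At second order,
\[
(\p_1+\lambda)\Sigma_2^t=U\p_1\Sigma_1^t-\tfrac12(|\nabla\Sigma_1|^2)^t.
\]
With $\alpha_j=it\cot\varphi_j$ we have
\[
U\p_1\Sigma_1^t=-\sum_{j\ne1}\frac{\alpha_ja_{j,t}}{\alpha_j+\lambda}\,(\p_1-\alpha_j)(e^{\alpha_jx_1}W).
\]
Multiply the second order equation by a high power $q(\lambda)$ of $\delta(\lambda/it)$ and apply (\ref{elim}) with $\cA=\p_1$. The last sum becomes the left-hand side of (\ref{sec}), and the term $\frac12|\nabla\Sigma_1|^2$ gives the right-hand side. $\Box$

\begin{lemma}\label{anal}
All the $V_j$ are real-analytic.
\end{lemma}
\pf Choose $t$ with $\p_1G^t\not\equiv0$. The function $(V_j^2)^t$ is a single exponential. For $i\ne j$, the coefficient of $e^{iKx_1}$ in $(V_iV_j)^t$ is $\hat V(k')\hat V(k'')$, where $k'+k''=(K,t)$, $k'\parallel e_i$ and $k''\parallel e_j$. Clearly $|K|\le|k'|+|k''|$. Also $|k'|,|k''|\ge c|K|$ for large $|K|$, since neither $e_i$ nor $e_j$ is parallel to $e_1$. By (\ref{sec}), for large $|K|$ the coefficient of $e^{iKx_1}$ in $W\p_1G^t$ is bounded by a constant times the sum of the moduli of these products.

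For $Y<\infty$ introduce the norms
\begin{equation}\label{norm}
\|f\|_{A,\eta}=\sum_K|\hat f(K)|(1+|K|)^Ae^{\eta\min(|K|,Y)}.
\end{equation}
The frequencies in (\ref{Gt}) differ by multiples of the basic frequency of $U$. So Proposition \ref{divide} gives a number $B$, independent of $A$, such that $\|U\|_{A,\eta}\le C\|W\p_1G^t\|_{A+B,\eta}$ for small $\eta$. Take $B$ large enough to serve for every choice of the line labelled $1$. Put $A=B+1$ and $X(\eta)=\sum_j\|V_j\|_{A,\eta}$.

Let $K_1$ be large and $0\le\eta\le1/K_1$. The frequencies $|K|\le K_1$ contribute at most $e\|W\p_1G^t\|_{A+B,0}$ to $\|W\p_1G^t\|_{A+B,\eta}$. The others contribute at most $CK_1^{B-A}X(\eta)^2$. Summing over the lines, we obtain
\[
X(\eta)\le C_1+C_1X(\eta)^2/K_1,\qquad X(0)\le C_1,
\]
with $C_1$ independent of $K_1$ and $Y$. If $K_1>4C_1^2$, the continuous function $X$ cannot take the value $2C_1$. Hence $X(1/K_1)<2C_1$, and we let $Y\to\infty$. $\Box$

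\medskip
Let $\sigma\in(0,\infty]$ be the largest number such that all the $V_j$ are holomorphic in the strip $|\Im\zeta|<\sigma$. We reach a contradiction separately for finite and infinite $\sigma$.

\subsubsection*{Singularities at a finite distance}
Let $\sigma<\infty$. Label the lines so that $U=V_1$ is not holomorphic in a wider strip. For real $x_2$, the functions $V_j(e_j\cdot x)$ with $j\ne1$ are holomorphic in the wider strip $|\Im x_1|<\sigma/\theta$. By the ordinary differential equation (\ref{sec}), so is $W\p_1G^t$. Choosing $t$ with $\p_1G^t\not\equiv0$, we see that $W$ is meromorphic there. Hence $U=W'$ has a pole $z$ with $\Im z=\sigma$, of order $\kappa\ge2$. With $\xi=x_1-z$, write
\[
U=\gamma\xi^{-\kappa}+\ldots,\quad\gamma\ne0,\qquad G=\sum_{a\ge0}\xi^ag_a(x_2).
\]
Let $m\ge1$ be the least positive index with $g_m\not\equiv0$. It exists because $G$ depends on $x_1$. We are going to show that $G$ is even in $\xi$.

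\medskip\noindent{\em Step 1: the grading.} By Lemma \ref{local}, $\psi_n$ and $\Sigma_n$ are meromorphic at $\xi=0$, and they are rational in $s$. Expand them at $\xi=0$, $s=\infty$. Then $\psi$ and $\Sigma$ become formal sums of monomials $\eps^n\xi^as^{-b}f(x_2)$ in which, for each $n$, the exponents $a,b$ are bounded below. Give such a monomial the weight $\kappa n+a+b$, and let $\wt X$ be the infimum of the weights occurring in $X$. In a homogeneous series, the coefficient of each power of $\eps$ is a Laurent polynomial in $\xi$ and $s$. Put
\[
\chi=(1-2\gamma\eps\xi^{-\kappa})^{1/2},\qquad\cD=\chi\,\p_\xi+s\,\p_2.
\]
Thus $\cD$ is the transport operator of the limiting pendulum and the rotator.

The operators $\p_\xi+s\p_2$ and $\cD$ lower the weight of a homogeneous series by one. They are injective on homogeneous series with zero mean in $x_2$: look at the lowest power of $\eps$, and in it at the highest power of $s$. So for both operators
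\begin{equation}\label{inj}
\avr X=0\quad\Longrightarrow\quad\wt(\cD X)=\wt\big((\p_\xi+s\p_2)X\big)=\wt X-1.
\end{equation}
Induction on the power of $\eps$ in (\ref{mean}), (\ref{osc}) now gives $\wt\psi\ge0$ and $\wt\Sigma\ge\kappa+1$. It follows from (\ref{mean}) that $\wt(\psi-\chi)\ge1$.

Let $T=\int d\xi/\chi=\xi+O(\eps)$ be the time along the pendulum, obtained by termwise integration. It contains no logarithms, as $\kappa\ge2$. If $X$ is homogeneous, then $e^{\lambda T}(\cD X)^t/\chi=\p_\xi(e^{\lambda T}X^t)$. Therefore
\begin{equation}\label{res}
\Res_{\xi=0}\ e^{\lambda T}\chi^{-1}(\cD X)^t=0
\end{equation}
identically in $\eps$ and $\lambda$, the residue being taken at each order in $\eps$.

\medskip\noindent{\em Step 2: comparison with a separable system.} Let $\Sigma^0(x_2)$ be the formal solution with zero mean of
\[
s\,\p_2\Sigma^0+\eps g_0+\tfrac12\{(\p_2\Sigma^0)^2\}=0.
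\]
It is the analogue of $\Sigma$ for the potential $U(x_1)+g_0(x_2)$. It consists of monomials $\eps^ns^{1-2n}f(x_2)$, so $\wt\Sigma^0\ge\kappa+1$. The difference $\Xi=\Sigma-\Sigma^0$ satisfies
\begin{equation}\label{diff}
\psi\,\p_\xi\Xi+s\,\p_2\Xi+\eps(G-g_0)+\{\p_2\Sigma^0\,\p_2\Xi+\tfrac12|\nabla\Xi|^2\}=0.
\end{equation}
The term in braces and $(\psi-\chi)\p_\xi\Xi$ have weight at least $\wt\Xi$. By (\ref{inj}), $\wt\Xi=\kappa+m+1$, and the component $\Xi_*$ of this weight solves
\[
\cD\,\Xi_*=-\eps\xi^mg_m.
\]
Apply (\ref{res}) with a harmonic $t$ for which $g_m^t\ne0$. Proposition \ref{pole} shows that $\kappa=2$ and $m$ is even. Consequently $T^2=\xi^2-2\gamma\eps$, and $\xi^m=P(T)$ for a monic polynomial $P$ of degree $m$. Since $\chi\p_\xi=\p_T$ and $\cD$ is injective,
\begin{equation}\label{xis}
\Xi_*^t=-\eps g_m^t\sum_{a=0}^m(-1)^a\lambda^{-a-1}P^{(a)}(T).
\end{equation}

\medskip\noindent{\em Step 3: parity.} Split $\psi=\psi_e+\psi_o$ and $\Xi=\Xi_e+\Xi_o$ into parts of even and odd weight. The series $\Sigma^0$ and $\Xi_*$ have odd weights. Put $\Sigma_o=\Sigma^0+\Xi_o$, and let $U_o$, $G_o$ be the parts of $U$, $G$ which are odd in $\xi$. The components of odd weight in (\ref{mean}) and (\ref{diff}) give
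\begin{align*}
&\psi_e\psi_o+\eps U_o+\avr{\nabla\Sigma_o\cdot\nabla\Xi_e}=0,\\
&\psi_e\p_\xi\Xi_e+s\p_2\Xi_e+\psi_o\p_\xi\Xi_o+\eps G_o+\{\nabla\Sigma_o\cdot\nabla\Xi_e\}=0.
\end{align*}
We have $\wt\Sigma_o\ge3$ and $\wt(\psi_e-\chi)\ge2$. Eliminating $\psi_o$, we obtain
\begin{equation}\label{par}
\cD\,\Xi_e=\eps U_o\psi_e^{-1}\p_\xi\Xi_o-\eps G_o+{\cal O},\qquad\wt{\cal O}\ge\wt\Xi_e+1.
\end{equation}

Suppose $G_o\ne0$. Let $w<\infty$ be the smaller of the weights of the first two terms on the right. By (\ref{inj}), $\wt\Xi_e\ge w+1$, so ${\cal O}$ has no component of weight $w$. The component of weight $w$ in (\ref{par}) therefore reads
\[
\cD X=\eps u\,\xi^{m_0}\chi^{-1}\p_\xi\Xi_*-\eps\,\xi^{m_1}g(x_2).
\]
Here $X$ is homogeneous, $m_0\ge-1$ and $m_1\ge1$ are odd, and the constant $u$ and the zero-mean function $g$ are not both zero. By (\ref{res}), for every $t\ne0$,
\[
u\,\Res\,e^{\lambda T}\xi^{m_0}\chi^{-3}\,\p_T\Xi_*^t=g^t\,\Res\,e^{\lambda T}\xi^{m_1}\chi^{-1}.
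\]
The series $\chi^{-1}$ and $\chi^{-3}$ contain every power of $\eps\xi^{-2}$ with a nonzero coefficient. Hence $\Res\,\xi^{m_0}\chi^{-3}\ne0$ and $\Res\,\xi^{m_1}\chi^{-1}\ne0$.

Take $t$ with $g_m^t\ne0$. By (\ref{xis}), the coefficient of $\lambda^{-m}$ on the left is
\[
\pm\, m!\,\eps u\,g_m^t\,\Res\,\xi^{m_0}\chi^{-3},
\]
while the right-hand side has no negative powers of $\lambda$. So $u=0$. The coefficient of $\lambda^0$ now gives $g^t=0$ for all $t$. This is a contradiction, and thus $G_o=0$.

\medskip\noindent{\em Step 4: the conjugate pole.} We have shown that $G^t(2z-x_1)=G^t(x_1)$ for all $t$. As $U$ is real, it also has a pole at $\bar z$, to which the same argument applies. Hence every $G^t$ has the period $2(z-\bar z)=4i\sigma$. Translation by this period multiplies the $j$th term of (\ref{Gt}) by $e^{-4\sigma t\cot\varphi_j}$. So $a_{j,t}=0$ whenever $\cot\varphi_j\ne0$, and every $G^t$ is constant. This contradiction excludes $\sigma<\infty$.

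\subsubsection*{Singularities at infinity}
Now let all the $V_j$ be entire, and put
\[
h(r)=\log\max_j\max_{\Im\zeta=r}|V_j(\zeta)|.
\]
This function is even, convex and unbounded. Take the sequence of pairs $(r,\nu)$ from Proposition \ref{growth} and put $M=e^{h(r)}$, so that $\nu=M^{o(1)}$. All limits below are taken along this sequence, and we pass to subsequences freely. We may assume that the maximum is always attained on the same line, labelled $1$, at a point $z$ with $\Im z=r$. Put $x_1=z+i\xi/\nu$. Then $|U(x_1)/U(z)|\le e^{\Re\xi+o(1)}$ locally uniformly in $\xi$. By Montel's and Liouville's theorems,
\begin{equation}\label{wall}
U(z+i\xi/\nu)/U(z)\to e^\xi\quad\mbox{locally uniformly.}
\end{equation}

\medskip\noindent{\em Step 1: the size of $G$.} Let $\mu$ be the maximum of $|\hat V(k)|e^{-k_1r}$ over the spectrum of $G$, attained at $k^*$. The spectrum is symmetric and contains a vector with $k_1\ne0$. So $\mu\to\infty$ and $k_1^*<0$ for large $r$.

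On this spectrum $|k_1|\le\theta|k|$, and $|\hat V(k)|\le e^{h(\rho)-|k|\rho}$ for all $\rho\ge0$. Taking $\rho=\theta r$ and using convexity, we get
\begin{equation}\label{mu}
\mu\le e^{h(\theta r)}\le CM^\theta.
\end{equation}
Taking $\rho=r$ and using $h(r)\le2\nu r$, we get
\[
|\hat V(k)|e^{-k_1r}\le e^{-(1-\theta)|k|r/2}\quad\mbox{for}\quad|k|\ge4\nu/(1-\theta).
\]
It follows that $|k^*|=O(\nu)$. It also follows that, for bounded $\xi$ and real $x_2$, each fixed derivative of $G$ is at most $\mu M^{o(1)}$. By (\ref{wall}), each fixed derivative of $U$ is at most $M^{1+o(1)}$.

Put $t=k_2^*$, so that $c\le|t|\le C\nu$. We may assume that $t/\nu\to\tau$. Consider
\[
g(\xi)=G^t(z+i\xi/\nu)=\sum_{j\ne1}A_je^{\beta_j\xi},\qquad\beta_j=-\frac t\nu\cot\varphi_j.
\]
All $|A_j|\le\mu$. The term $j^*$ which comes from $k^*$ has $|A_{j^*}|=\mu$ and $\beta_{j^*}>0$.

Let $\mathfrak m=\max_{1\le a\le N}|g^{(a)}(0)|$. Applying $\p_\xi\prod_{j\ne1,j^*}(\p_\xi-\beta_j)$ to $g$ at $\xi=0$ gives
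\begin{equation}\label{low}
\mathfrak m\ge c\mu(|t|/\nu)^N\ge\mu M^{-o(1)}.
\end{equation}
The function $g$ solves the equation $\p_\xi\prod_{j\ne1}(\p_\xi-\beta_j)g=0$, whose coefficients are bounded. So we may assume that $(g-g(0))/\mathfrak m$ converges locally uniformly to a non-constant function $\tilde g$. There are two possibilities.
\begin{itemize}
\item If $\tau=0$, then $\tilde g$ is a non-constant polynomial.
\item If $\tau\ne0$, the limits of the $\beta_j$ are distinct and $\mathfrak m$ is comparable to $\mu$. Then $\tilde g$ is a linear combination of real exponentials, and it contains some $e^{\beta\xi}$ with $\beta>0$.
\end{itemize}

\medskip\noindent{\em Step 2: the limit of the transport equation.} Let $\cA=\sqrt{1-2\eps U}\,\p_1$. By Lemma \ref{local}, the harmonic $t$ of (\ref{osc}) can be written as
\[
(\cA+\lambda)\Sigma^t+\eps G^t=\sum_{a\ge2}\eps^a\rho_a,
\]
where every term of $\rho_a$ contains $G$ at least twice. After clearing denominators, the coefficients of $\rho_a$ in $s$, and each of their fixed derivatives, are therefore at most $\mu^2M^{a-2+o(1)}$ for bounded $\xi$.

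Let $s_l$ be the roots of $\delta$. Fix $n$ and work modulo $\eps^{n+2}$. Multiply by $\delta^w$, where $w=w(n)$ clears all the denominators, apply (\ref{elim}), and divide by $\eps$. Since $t=M^{o(1)}$ in modulus, this gives
\[
\cA\prod_l(\cA+its_l)^w\,G^t=\sum_{a=1}^n\eps^a\,O\big(\mu^2M^{a-1+o(1)}\big)\pmod{\eps^{n+1}}.
\]
The extra factor $\cA$ has been applied so that $G^t$ can be replaced by $G^t-G^t(z)$.

Now replace $\eps$ by $\eps/U(z)$, pass to the variable $\xi$, and divide by $\mathfrak m$ and by the appropriate power of $-i\nu$. By (\ref{mu}) and (\ref{low}), the coefficients on the right are $O(M^{\theta-1+o(1)})$ and tend to zero. By (\ref{wall}), in the limit
\begin{equation}\label{lim}
D\prod_l(D-\tau s_l)^{w}\,\tilde g=0\pmod{\eps^{n+1}},\qquad D=\sqrt{1-2\eps e^\xi}\,\p_\xi.
\end{equation}

\medskip\noindent{\em Step 3: the limiting pendulum.} The substitution $\xi=T-2\log(1+\eps e^T/2)$ turns $D$ into $\p_T$. Let $\tilde g_n(T)$ be the coefficient of $\eps^n$ in $\tilde g$ after this substitution. By (\ref{lim}), $\tilde g_n$ is an exponential polynomial whose exponents lie in the finite set $\{0\}\cup\{\tau s_l\}$, and this set does not depend on $n$.

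On the other hand,
\[
e^{\beta\xi}=\sum_{n\ge0}\binom{-2\beta}{n}\Big(\frac\eps2\Big)^ne^{(\beta+n)T},
\]
and the binomial coefficients are nonzero for $\beta>0$. So if $\tau\ne0$, the exponent $\beta+n$ occurs in $\tilde g_n$ for every $n$. If $\tau=0$, let $\tilde g=c\,\xi^a+\ldots$ have degree $a\ge1$. For $n\ge1$ the function $\tilde g_n$ is then $e^{nT}$ times a polynomial with the leading term $ca(-1)^n2^{1-n}n^{-1}T^{a-1}$. So the exponent $n$ occurs for every $n$.

Both cases are impossible for large $n$. This excludes $\sigma=\infty$ and proves Theorem \ref{three}. $\Box$

\sect{Appendix}
\renewcommand{\theproposition}{A.\arabic{proposition}}

We collect here four auxiliary statements. The first is a version of Ziglin's lemma \cite{Zi}.

\begin{proposition}\label{lead}
The leading homogeneous part of a polynomial integral of (\ref{ham}) does not depend on $x$. If there are $d$ polynomial integrals independent at some point, then there are $d$ polynomial integrals with independent leading parts.
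\end{proposition}
\pf The leading part is an integral of the free motion. It does not depend on $x$, since the free orbits are dense in $\T^d\times\{y\}$ for a dense set of $y$.

The given integrals are algebraically independent. So for large $n$ the space of integrals of degree at most $n$ has dimension at least $cn^d$. The span of their leading parts has the same dimension. Suppose that at most $b<d$ leading parts can be independent, and choose $b$ independent ones, with $b$ maximal. Near a generic point, every leading part is a function of these. Restriction to a $b$-dimensional affine plane transverse to their level sets is then injective on the span. So the dimension is $O(n^b)$, a contradiction. $\Box$

\begin{proposition}\label{divide}
Let $Q(x)\not\equiv0$ be a finite sum of exponentials whose real frequencies differ by integer multiples of $\omega$. There are $B,\eta_0>0$ such that, for every $A\ge0$ and every smooth $2\pi/\omega$-periodic $f$, the norms (\ref{norm}) satisfy
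\[
\|f\|_{A,\eta}\le C\|Qf\|_{A+B,\eta},\qquad0\le\eta\le\eta_0,
\]
with $C$ independent of $f$, $\eta$ and $Y$.
\end{proposition}
\pf The weights in (\ref{norm}) are submultiplicative and increase with $|K|$. Up to an exponential factor and a constant, $Q$ is a product of factors $e^{i\omega x}-\rho$, and it suffices to treat one of them. If $|\rho|\ne1$, its reciprocal is analytic and has bounded norm for small $\eta$.

Let $|\rho|=1$, and let $f_n$, $F_n$ be the Fourier coefficients of $f$ and $F=(e^{i\omega x}-\rho)f$. Then $F_n=f_{n-1}-\rho f_n$, and $f_n\to0$ as $n\to\pm\infty$. So $|f_n|\le\sum_{l>n}|F_l|$ for $n\ge0$, and $|f_n|\le\sum_{l\le n}|F_l|$ for $n<0$. Summation gives $\|f\|_{A,\eta}\le C\|F\|_{A+1,\eta}$. $\Box$

\begin{proposition}\label{pole}
Let $\kappa\ge2$ and $m\ge1$ be integers and $\gamma\ne0$. Let $\chi=(1-2\gamma\eps\xi^{-\kappa})^{1/2}$ and $T=\int d\xi/\chi$, as in section 5. If $\Res_{\xi=0}\,e^{\lambda T}\xi^m\chi^{-1}=0$ identically in $\eps$ and $\lambda$, then $\kappa=2$ and $m$ is even.
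\end{proposition}
\pf Fix $\eps\ne0$. The series for $\chi$ and $T$ converge for large $|\xi|$, and $T$ is a local coordinate at $\xi=\infty$. Expanding the hypothesis in powers of $\lambda$ gives $\oint\xi^mT^a\,dT=0$ over a large circle, for all $a\ge0$. So $\xi^m$ is a polynomial in $T$, of degree $m$.

The identity $(d\xi/dT)^2+2\gamma\eps\xi^{-\kappa}=1$ continues analytically to a punctured neighbourhood of a root $T_0$ of this polynomial. Let $b$ be the multiplicity of the root, and put $\beta=b/m$ and $v=T-T_0$. Then $\xi$ is $v^\beta$ times a holomorphic function which does not vanish at $v=0$. So the identity reads
\[
v^{2\beta-2}f_1(v)+v^{-\kappa\beta}f_2(v)=1,
\]
where $f_1,f_2$ are holomorphic and nonzero at $v=0$. The second term is unbounded, which forces $2\beta-2=-\kappa\beta$. Then $v^{\kappa\beta}=f_1+f_2$ is holomorphic, so $\kappa\beta=2-4/(\kappa+2)$ is an integer. Hence $\kappa=2$, $\beta=\frac12$ and $m=2b$. $\Box$

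\begin{proposition}\label{growth}
Let $h$ be an even, convex, unbounded function on $\R$. There is a sequence of pairs $(r,\nu)$, with $r\to\infty$, along which $c\le\nu\le Ch(r)^2$ for some $c,C>0$, $h(r)\le2\nu r$, and
\[
h(r+\eta/\nu)\le h(r)+\eta+o(1)\quad\mbox{locally uniformly in }\eta\in\R.
\]
\end{proposition}
\pf Let $b\to\infty$ and $\Phi(r)=\sqrt b/(b-r)$. Let $r$ maximize $h-\Phi$ on $[0,b)$, and put $\nu=\Phi'(r)=\Phi(r)^2/\sqrt b$. Comparison with the point $b/2$ shows that $h(r)\to\infty$, so $r\to\infty$.

The convex function $h$ is touched from above at $r$ by $\Phi$ plus a constant, so $h'(r)=\nu$. Hence $\nu\ge c$ and $h(r)\le h(0)+\nu r\le2\nu r$. In particular $\Phi(r)\to\infty$. Comparison with the point $0$ gives $\Phi(r)\le h(r)+O(1)$, whence $\nu\le Ch(r)^2$. Finally,
\[
h(r+\eta/\nu)-h(r)\le\Phi(r+\eta/\nu)-\Phi(r)=\frac{\eta}{1-\eta/\Phi(r)}=\eta+o(1).\quad\Box
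\]

\end{document}
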